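\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[a4paper, margin=3cm]{geometry}

\newcommand{\Fl}{\mathbf{F}_\ell}
\newcommand{\Ftr}{\mathbf{F}_{\ell,\mathrm{tr}}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Hopt}{\mathcal{H}_\bullet}
\newcommand{\Veff}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bi}{{\star,\star}}
\newcommand{\ia}{\mathfrak{a}}
\newcommand{\im}{\mathfrak{m}}
\newcommand{\acc}[2]{\left<#1,#2\right>}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theorem}[subsubsection]{Theorem}
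\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{theorem1}[subsection]{Theorem}
\newtheorem{proposition1}[subsection]{Proposition}

\title{A short computation of the motivic Steenrod algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\renewcommand{\abstractname}{Résumé}
\begin{abstract}
Sur un corps parfait où $\ell$ est inversible, on détermine les
endomorphismes du spectre $H$ de cohomologie motivique modulo $\ell$ en
étudiant une seule opération de puissance sur $H\wedge H$. On retrouve ainsi
les théorèmes de Voevodsky, de Riou et de Hoyois--Kelly--Østvær sans
puissances symétriques, sans désingularisation et sans foncteur de
réalisation.
\end{abstract}

\renewcommand{\abstractname}{Abstract}
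\begin{abstract}
Let $H$ be the mod $\ell$ motivic cohomology spectrum over a perfect field
in which $\ell$ is invertible. We give a short proof that the endomorphisms
of $H$ form the motivic Steenrod algebra and that only the zero endomorphism
is stably phantom. The proof studies a single power operation on
$H\wedge H$. It uses no symmetric powers, no resolution of singularities or
alterations, and no realization functor.
\end{abstract}

\tableofcontents

\bigskip

Let $k$ be a perfect field, $\ell$ a prime invertible in $k$, and
$H\in\SH(k)$ the spectrum representing motivic cohomology with coefficients
in $\Fl$. The aim of this article is to prove directly that the admissible
monomials in $\beta$ and the $P^i$ form a basis, over $H^\bi(k)$, of the
bigraded ring of endomorphisms of $H$, and that an endomorphism which acts by
zero on the cohomology of spaces is zero (Theorem~\ref{theorem-main}). In
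characteristic zero, this is the theorem of Riou \cite[Théorème~6.2]{riou}.

Riou deduces it from Voevodsky's determination of the stable operations
\cite{voevodsky-em} and from several steps of its proof. That proof
describes the motivic Eilenberg--Mac Lane spaces by symmetric powers and
shows that their motives are sums of Tate motives. It uses resolution of
singularities to return to smooth schemes, and ends by a comparison with the
known answer in topology. Hoyois, Kelly and Østvær \cite{hko} extended the
method to positive characteristic by means of Gabber's alterations and étale
cohomology. Bachmann and Hopkins \cite{bachmann-hopkins} have recently
settled the case $\ell=\operatorname{char}k$, with a model of the
Eilenberg--Mac Lane spaces which is special to that case. We say nothing here
about that case, nor about unstable operations.

Our argument does not compute the motive of any Eilenberg--Mac Lane space
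beyond $B\mu_\ell$. Put $R=H\wedge H$. The Milnor classes $\xi_i$ and
$\tau_i$ can be defined in the homotopy of $R$ without any knowledge of $R$,
and the whole difficulty is to show that they generate. Let $\ia$ be the
ideal they span. The degree zero component of the total power operation is an
endomorphism $\varphi_0$ of $R$, and we look at it in two ways.
\begin{itemize}
\item On classes of bidegree $(0,0)$ of a space, $\varphi_0$ is the $\ell$-th
power. It therefore vanishes on suspensions, and this makes it locally
nilpotent on the complement of $H$ in $R$.
\item Every class on a compact spectrum is a pullback of a product of classes
coming from the two factors $H$, on each of which $P^0=\Id$. By the Cartan
formula, $\varphi_0$ is the identity modulo $\ia$.
\end{itemize}
Thus $R=H+\ia R$ on compact spectra, and an induction on the degree finishes
the proof of generation.

Apart from the foundations of motivic homotopy theory and motivic cohomology,
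we use three published results, which are stated where they are needed:
Morel's connectivity theorem (\S\ref{subsection-veff}), the cohomology ring
of $B\mu_\ell$ (\S\ref{subsection-bmu}), and the norm functors of Bachmann
and Hoyois (\S\ref{subsection-norms}). No result of \cite{riou},
\cite{voevodsky-em} or \cite{hko} is used. Neither are the Adem relations,
the vanishing of the Bockstein on the total operation, the topological
Steenrod algebra, the computation of the zero slice of the sphere, or the
norm residue theorem.

The idea of obtaining generators by computing a power operation in two ways
is due to Quillen \cite{quillen}, who applied it to complex cobordism. The
closest motivic work is that of Tausendpfund \cite{tausendpfund}, who adapts
Quillen's argument to $\mathrm{MGL}$ over fields containing all $\ell$-power
roots of unity, with the help of the norm residue theorem. Power operations
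on $H\wedge H$ were computed by Steinberger \cite[Chapter~III]{bmms} in
topology and by Bachmann, Elmanto and Heller \cite{beh-power} motivically for
$\ell=2$, in both cases with the structure of $H\wedge H$ already known. What
is new here, as far as we know, is their use to establish that structure.

Section~\ref{section-connectivity} gives the connectivity property of $H$
that we need. Section~\ref{section-milnor} defines $\xi_i$ and $\tau_i$,
following Milnor \cite{milnor} and Voevodsky \cite{voevodsky-reduced}.
Section~\ref{section-total} sets up the total operation. The argument outlined
above occupies \S\ref{subsection-generation}, and
\S\ref{subsection-independence} reproves Milnor's triangularity lemma, which
gives linear independence. The theorem follows in
Section~\ref{section-endomorphisms}. The appendix contains short proofs of
two known properties of $H$.

\section{Connectivity of the spectrum $H$}
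\label{section-connectivity}

We regard $\SH(k)$ as a stable $\infty$-category, so that colimits are
homotopy colimits, and we omit $\Sigma^\infty$. We write
$T=\Aff^1/(\Aff^1-\{0\})$ and $\Sigma=\Sigma^{1,0}$. For spectra $E$ and $X$,
we put $E^{p,q}(X)=[X,\Sigma^{p,q}E]$; the cohomology of a pointed space is
therefore reduced. For $Y\in Sm/k$, $E^{p,q}(Y)$ means $E^{p,q}(Y_+)$, and
$E^\bi=E^\bi(\Spec k)$. The integer $q$ is the weight.

By definition $H=\colim_n T^{-n}\wedge K_n$, where
$K_n=\Ftr(\Aff^n)/\Ftr(\Aff^n-\{0\})$. It is a commutative ring spectrum with
Thom classes and Chern classes, and products are graded commutative for the
first degree. For $Y$ smooth and connected, $H^{p,q}(Y)=0$ if $q<0$,
$H^{\star,0}(Y)$ is $\Fl$ placed in degree $0$, and
$H^{1,1}(Y)=H^1_{\text{\'et}}(Y,\mu_\ell)$ (see \cite{mvw}).

\subsection{Very effective spectra}
\label{subsection-veff}

\begin{definition}
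The category $\Veff$ of very effective spectra is the smallest full
subcategory of $\SH(k)$ which contains $Y_+$ for all $Y\in Sm/k$ and is
stable under colimits and extensions. Very effective spectra over another
base are defined in the same way.
\end{definition}

This category is stable under smash products and retracts. Morel's
connectivity theorem \cite{morel} has the following standard consequences for
$E\in\Veff$ (for the second, see \cite[Proposition~4]{bachmann}).
\begin{itemize}
\item[(V1)] $E^{p,q}(Y)=0$ if $Y\in Sm/k$ and $p-q>\dim Y$. Hence, for a
compact spectrum $X$, $E^{p,q}(X)=0$ when $p-q$ is large enough.
\item[(V2)] The Nisnevich sheaf associated with $Y\mapsto E^{1,0}(Y)$ is
zero. If the one associated with $Y\mapsto E^{0,0}(Y)$ is also zero, then
$E\in\Sigma\Veff$.
\end{itemize}
The next property is immediate from the definition.
\begin{itemize}
\item[(V3)] If a spectrum $L$ satisfies $L^{p,0}(Y)=0$ for all $p<0$ and
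$Y\in Sm/k$, then $[E,L]=0$ for all $E\in\Sigma\Veff$.
\end{itemize}

\subsection{The cofibre of the unit}

\begin{proposition}\label{proposition-connectivity}
The spectrum $H$ belongs to $\Veff$, and the cofibre $\overline H$ of the
unit $\mathbf 1\to H$ belongs to $\Sigma\Veff$.
\end{proposition}

The first assertion is well known, and is proved in
Proposition~\ref{proposition-effective}. It implies $\overline H\in\Veff$.
The sheaf associated with $H^{0,0}$ is the constant sheaf $\Fl$, which is
generated by the unit. The sheaf associated with $\mathbf 1^{1,0}$ is zero by
(V2). So the sheaf associated with $\overline H{}^{0,0}$ is zero, and (V2)
gives the second assertion.

\begin{corollary}\label{corollary-weight-zero}
Every morphism $H\to\Sigma^{p,q}H$ with $q<0$ is zero. For $n\geq1$ and
$S\in Sm/k$, the multiplication is the only morphism $H_S^{\wedge n}\to H_S$
in $\SH(S)$ which preserves the unit. In particular, an endomorphism of $H$
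which preserves the unit is the identity.
\end{corollary}

Here and below, a subscript $S$ denotes pullback to $S$. For the first
assertion, apply (V3) to $E=\Sigma H$ and $L=\Sigma^{p+1,q}H$. The cofibre
$Q$ of $\mathbf 1\to H^{\wedge n}$ is an iterated extension of the spectra
$H^{\wedge j}\wedge\overline H$, so it belongs to $\Sigma\Veff$. By (V3),
$[Q_S,H_S]=[Q\wedge S_+,H]=0$, which gives the second.

\subsection{Stable operations}

A stable operation of bidegree $(a,b)$ on the cohomology theory defined by a
spectrum $E$ is a family of maps $E^{2q,q}(X)\to E^{2q+a,q+b}(X)$, for
$q\geq0$, which are natural in $X\in\Hopt(k)$ and commute with
$T$-suspension.

\begin{lemma}\label{lemma-lift}
Every stable operation is induced by a morphism $E\to\Sigma^{a,b}E$.
\end{lemma}

Let $E_q=\Omega^\infty(T^q\wedge E)$, so that $E=\colim_q T^{-q}\wedge E_q$.
The values of the operation on the tautological classes form an element of
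$\lim_q E^{a,b}(T^{-q}\wedge E_q)$. By the Milnor exact sequence, this
element comes from $E^{a,b}(E)$.

\section{The classes $\xi_i$ and $\tau_i$}
\label{section-milnor}

We consider $R=H\wedge H$ as an $H$-algebra through the left factor, and we
omit this morphism $H\to R$ from the notation. The inclusion of the right
factor is a morphism of ring spectra $\lambda\colon H\to R$. From now on, $E$
denotes either $H$ or $R$.

\subsection{The cohomology of $B\mu_\ell$}
\label{subsection-bmu}

We recall the computation of \cite[\S6]{voevodsky-reduced}. For $m\geq1$, let
$U_m=\Aff^m-\{0\}$ and $S_m=\mu_\ell\backslash U_m$. Let $u\in H^{1,1}(S_m)$
be the class of the torsor $U_m\to S_m$, and let $v=\beta u$. The scheme
$S_m$ is the complement of the zero section in $\OO(-\ell)$ over
$\PP^{m-1}$, and $v$ is the pullback of $\pm c_1(\OO(1))$. On the fibre
$S_1\simeq\Gm$, the class $u$ generates the reduced cohomology. The Gysin
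triangle splits modulo $\ell$. Thus the classes $v^j$ and $uv^j$, for
$0\leq j<m$, identify the $H$-module $H\wedge S_{m+}$ with a finite sum of
suspensions of $H$. We have $v^m=0$, and
\begin{equation}\label{equation-u-square}
u^2=0\quad\text{if }\ell\neq2,\qquad\qquad
u^2=\tau v+\rho u\quad\text{if }\ell=2,
\end{equation}
where $\tau\in H^{0,1}$ and $\rho\in H^{1,1}$ are the classes of $-1$
\cite[Theorem~6.10]{voevodsky-reduced}.

For a spectrum $X$, we use $E^\bi(X\wedge B_+)$ as an abbreviation for
$\lim_m E^\bi(X\wedge S_{m+})$, the limit being taken in each bidegree. A
homogeneous element of $E^\bi(X\wedge B_+)[v^{-1}]$ is then uniquely a
Laurent series
\[\sum_{j\gg-\infty}(a_j+b_ju)v^j,\qquad a_j,b_j\in E^\bi(X).\]
We call $a_0$ its \emph{constant term}.

\subsection{The effect of $\lambda$ on $u$ and $v$}

\begin{proposition}\label{proposition-lambda}
There are unique elements $\xi_i\in R^{2-2\ell^i,1-\ell^i}$, for $i\geq1$,
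and $\tau_i\in R^{1-2\ell^i,1-\ell^i}$, for $i\geq0$, such that
\[\lambda(v)=v+\sum_{i\geq1}\xi_iv^{\ell^i},\qquad
\lambda(u)=u+\sum_{i\geq0}\tau_iv^{\ell^i}.\]
\end{proposition}

Since $v$ comes from projective space, we can write $\lambda(v)=f(v)$ and
$\lambda(u)=g(v)+h(v)u$, where $f$, $g$, $h$ are power series over $R^\bi$.
The map $(x,y)\mapsto(x_iy_j)$ induces a morphism $S_m\times S_m\to S_{m^2}$,
which pulls $u$ and $v$ back to $u_1+u_2$ and $v_1+v_2$. Since $\lambda$ is
natural and additive, $f$ and $g$ are additive series and $h$ is constant. In
characteristic $\ell$, an additive series involves only the monomials
$v^{\ell^i}$. Finally, $v|_{\PP^1}$ and $u|_{S_1}$ come from the sphere
spectrum, so they are fixed by $\lambda$. Hence $f'(0)=1$ and $h=1$.

\medskip

In particular $\lambda(v)$ is the product of $v$ and a unit, so $\lambda$
extends to Laurent series.

\begin{definition}
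Let $\ia\subset R^\bi$ be the ideal generated by the $\xi_i$ and the
$\tau_i$. Let $J=(\varepsilon_0,r_1,\varepsilon_1,r_2,\dots)$ be a sequence
of natural numbers, almost all zero, with $\varepsilon_i\in\{0,1\}$. We put
\[\omega_J=\prod_{i\geq0}\tau_i^{\varepsilon_i}\prod_{i\geq1}\xi_i^{r_i}\]
and denote the bidegree of this element of $R^\bi$ by $(-p_J,-q_J)$.
\end{definition}

\begin{lemma}\label{lemma-monomials}
Every monomial in the $\xi_i$ and $\tau_i$ is an $H^\bi$-linear combination
of the $\omega_J$.
\end{lemma}

If $\ell\neq2$, then $\tau_i^2=0$ by graded commutativity. If $\ell=2$, apply
$\lambda$ to \eqref{equation-u-square}. The coefficients of $u$, of $v$ and
of $v^{2^{i+1}}$ give in turn
\[\lambda(\rho)=\rho,\qquad\lambda(\tau)=\tau+\rho\tau_0,\qquad
\tau_i^2=(\tau+\rho\tau_0)\xi_{i+1}+\rho\tau_{i+1}.\]
The last relation lowers the number of factors $\tau_j$ in a monomial, and we
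conclude by induction on this number.

\section{The total operation on $H$ and on $H\wedge H$}
\label{section-total}

\subsection{Norms}
\label{subsection-norms}

Let $\pi\colon U\to S$ be a finite étale morphism of degree $\ell$ in $Sm/k$.
Pullback to $U$, followed by the norm $\pi_\otimes$, gives functors
$N\colon\Hopt(k)\to\Hopt(S)$ and $N\colon\SH(k)\to\SH(S)$. One should think
of $N$ as the $\ell$-th smash power twisted by $\pi$. We use the following
properties (\cite[\S\S3, 4, 13.1 and Example~7.25]{bachmann-hoyois}; for the
diagonal, see also \cite[\S6.2]{beh-colimits}).
\begin{itemize}
\item[(N1)] The functors $N$ are symmetric monoidal, commute with
$\Sigma^\infty$, and preserve very effective spectra.
\item[(N2)] For pointed \emph{spaces} $X$, there is a natural monoidal
morphism $\delta\colon X_S\to N(X)$. It extends the canonical map from $Y_S$
to the Weil restriction of $Y_U$, for $Y$ smooth and quasi-projective.
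\item[(N3)] $N(T)=\Th(V)$, where $V=\pi_\star\OO_U$, and
$\delta\colon T_S\to\Th(V)$ is induced by $\OO_S\subset V$.
\item[(N4)] These data commute with base change in $S$. If $\pi$ is split,
then $N(X)=X_S^{\wedge\ell}$ and $\delta$ is the diagonal.
\end{itemize}

Moreover, there is a morphism of ring spectra up to homotopy
$\mu\colon N(H)\to H_S$, which commutes with base change and is the
multiplication when $\pi$ is split (Proposition~\ref{proposition-mu}). The
morphism $\mu\wedge\mu\colon N(R)\to R_S$, again denoted by $\mu$, has the
same properties. Both inclusions $H\to R$ commute with $\mu$.

\subsection{The operations $P$ and $\varphi$}

We now take for $\pi$ the torsor $U_m\to S_m$. Then
$V=\bigoplus_{i=0}^{\ell-1}L^{\otimes i}$, where $L$ is a line bundle with
$c_1(L)=\pm v$. The Euler class of $V/\OO$ is therefore
\[e=(\ell-1)!\,v^{\ell-1}=-v^{\ell-1}.\]
Let $t\in H^{2\ell,\ell}(\Th V)$ be the Thom class and $\sigma\in H^{2,1}(T)$
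the tautological class. By (N3), $\delta^\star t=\sigma e$.

\begin{definition}
Let $X\in\Hopt(k)$, $q\geq0$ and $x\in E^{2q,q}(X)$. Over $S=S_m$, consider
the composite
\[X_S\xrightarrow{\ \delta\ }N(X)\xrightarrow{N(x)}\Th(V)^{\wedge q}\wedge
N(E)\xrightarrow{\ \mu\ }\Th(V)^{\wedge q}\wedge E_S\xrightarrow{\ t^q\ }
T^{q\ell}\wedge E_S.\]
As $m$ varies, these morphisms define $P(x)\in E^{2q\ell,q\ell}(X\wedge B_+)$.
We put
\[\varphi(x)=e^{-q}P(x)\in E^\bi(X\wedge B_+)[v^{-1}].\]
\end{definition}

The class $\varphi(x)$ has the same bidegree as $x$. The operation $\varphi$
is a motivic counterpart of the Tate-valued Frobenius of
\cite{nikolaus-scholze}.

\begin{proposition}\label{proposition-phi}
\begin{itemize}
\item[(a)] For external products, $\varphi(xy)=\varphi(x)\varphi(y)$.
\item[(b)] Each coefficient of the series $\varphi$ is a stable operation.
\item[(c)] The operation $\varphi$ commutes with both inclusions $H\to R$.
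\item[(d)] The constant term of $P(x)$ is $x^\ell$. It is zero if
$X=\Sigma X'$ for a pointed space $X'$.
\end{itemize}
\end{proposition}

Assertion (a) holds because $N$ and $\delta$ are monoidal and $\mu$ is
multiplicative. We have $P(\sigma)=\delta^\star t=\sigma e$, that is,
$\varphi(\sigma)=\sigma$. So (b) follows from (a).

Assertion (c) is clear for the left inclusion. By the Thom isomorphism,
$\lambda(t)=ct$ for a unique $c\in R^{0,0}(B_+)$, and applying
$\delta^\star$ gives $\lambda(e)=ce$. As $\lambda$ commutes with $\mu$, we
have $\lambda(P(x))=c^qP(\lambda x)$. Dividing by $\lambda(e)^q$ gives
$\lambda(\varphi(x))=\varphi(\lambda x)$.

For (d), let $k'=k(\mu_\ell)$. Since $[k':k]$ is prime to $\ell$, a transfer
argument shows that $E^\bi(X)$ injects into $E^\bi(X\wedge\Spec k'_+)$. Pull
$P(x)$ back to the $k'$-point of $S_1$ which is the image of $1\in U_1$. The
classes $u$ and $v$ vanish there, so we obtain the constant term. The
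covering $\pi$ is split there, so by (N4) we also obtain $x^\ell$. Finally,
the diagonal $X\to X^{\wedge\ell}$ of a suspension is null.

\begin{proposition}\label{proposition-leading}
For $x\in H^{2q,q}(X)$, the series $\varphi(x)$ is a finite sum of the form
\[\varphi(x)=x+\sum_{j<0}(a_j+b_ju)v^j.\]
\end{proposition}

By Proposition~\ref{proposition-phi}(b) and Lemma~\ref{lemma-lift}, the
coefficients $a_j$ and $b_j$ are given by endomorphisms of $H$ of weights
$-j$ and $-j-1$. By Corollary~\ref{corollary-weight-zero}, $a_j=0$ for $j>0$
and $b_j=0$ for $j\geq0$. Since $\varphi(1)=1$, the endomorphism giving $a_0$
preserves the unit, so it is the identity.

\subsection{The operations $P^i$}

For $i\geq0$ and $x\in H^{2q,q}(X)$, let $P^i(x)$ be the coefficient of
$e^{-i}$ in $\varphi(x)$. This is a stable operation of bidegree
$(2i(\ell-1),i(\ell-1))$, and we choose an endomorphism of $H$ which induces
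it. Let $\im\subset H^\bi$ be the ideal of elements of positive weight.

\begin{proposition}\label{proposition-cartan}
We have $P^0=\Id$ and $P^1v=v^\ell$. Moreover, $P^iv=0$ for $i>1$ and
$P^iu=0$ for $i>0$. For $x\in H^\bi(X)$ and $y\in H^\bi(Y)$, where $X$ and
$Y$ are pointed spaces,
\[P^n(xy)\equiv\sum_{i+j=n}P^i(x)P^j(y)\pmod{\im H^\bi(X\wedge Y)}.\]
\end{proposition}

Proposition~\ref{proposition-leading} gives $P^0=\Id$. For $x$ of bidegree
$(2,1)$, Proposition~\ref{proposition-phi}(d) gives $P^1x=x^\ell$, and
$P^ix=0$ for $i>1$ because $P(x)$ has no pole. We apply this to $v$ and to
the simplicial suspension of $u$.

For the product formula, we may suspend $x$ and $y$ into bidegrees of the
form $(2q,q)$. For $0<a<\ell$, raising the coordinates to the $a$-th power
induces an endomorphism of $S_m$. It pulls the covering $\pi$ back to itself,
so it fixes $P(x)$, and it multiplies $u$ and $v$ by $a$. The part of
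$\varphi(x)$ which does not involve $u$ is therefore exactly
$\sum_iP^i(x)e^{-i}$. We conclude by Proposition~\ref{proposition-phi}(a),
since $u^2\equiv0$ modulo $\im$.

\medskip

The $P^i$ are Voevodsky's reduced powers (cf.\
\cite[Example~7.25]{bachmann-hoyois}). Nothing below depends on this
comparison. We only use Proposition~\ref{proposition-cartan}, which also
holds for the operations as Voevodsky defines them
\cite[\S9]{voevodsky-reduced}, so the proof applies to either definition.

\section{The structure of $H\wedge H$}
\label{section-structure}

\subsection{The monomials $\omega_J$ generate}
\label{subsection-generation}

By Lemma~\ref{lemma-lift}, we can choose a morphism of spectra
$\varphi_0\colon R\to R$ which induces the constant term of $\varphi$.

\begin{lemma}\label{lemma-nilpotent}
Let $X$ be a compact spectrum. If $z\colon X\to R$ factors through an object
of $\Sigma\Veff$, then $\varphi_0^n(z)=0$ for $n$ large enough.
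\end{lemma}

In bidegree $(0,0)$ we have $\varphi=P$. By
Proposition~\ref{proposition-phi}(d), $\varphi_0$ therefore vanishes on
$R^{0,0}(\Sigma^iY_+)$ for $i\geq1$ and $Y\in Sm/k$. As $\Sigma^iY_+$ is
compact, the telescope
\[L=\colim\bigl(R\xrightarrow{\varphi_0}R\xrightarrow{\varphi_0}\cdots\bigr)\]
satisfies the hypothesis of (V3). So the image of $z$ in $[X,L]$ is zero, and
we conclude by compactness of $X$.

\begin{lemma}\label{lemma-identity}
Let $X$ be a compact spectrum. For every $z\colon X\to R$, we have
$\varphi_0(z)\equiv z$ modulo $\ia R^\bi(X)$.
\end{lemma}

We have $R=\colim_qT^{-2q}\wedge K_q\wedge K_q$, and $z$ factors through one
of the terms. By naturality, it is enough to prove the congruence for the
external product $\iota\cdot\lambda(\iota)\in R^{4q,2q}(K_q\wedge K_q)$,
where $\iota\in H^{2q,q}(K_q)$ is the tautological class.

Let us reduce the coefficients of Laurent series modulo $\ia$. By
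Proposition~\ref{proposition-lambda}, $\lambda(u)\equiv u$ and
$\lambda(v)^j\equiv v^j$ for all $j\in\mathbf Z$.
Propositions~\ref{proposition-phi} and \ref{proposition-leading} then give
\[\varphi(\iota\cdot\lambda(\iota))=\varphi(\iota)\cdot\lambda(\varphi(\iota))
\equiv\Bigl(\iota+\sum_{j<0}(a_j+b_ju)v^j\Bigr)
\Bigl(\lambda(\iota)+\sum_{j<0}\bigl(\lambda(a_j)+\lambda(b_j)u\bigr)v^j\Bigr).\]
Apart from $\iota\cdot\lambda(\iota)$, every term of this product involves a
negative power of $v$. This remains true after substituting
\eqref{equation-u-square}, since $u^2v^j$ occurs only with $j\leq-2$. The
constant term is thus $\iota\cdot\lambda(\iota)$.

\begin{proposition}\label{proposition-generation}
Let $X$ be a compact spectrum. Every element of $R^\bi(X)$ is a finite sum
$\sum_J\omega_Jx_J$ with $x_J\in H^\bi(X)$.
\end{proposition}

The multiplication splits the left inclusion, so
$R\simeq H\oplus(H\wedge\overline H)$. By
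Proposition~\ref{proposition-connectivity}, the second summand belongs to
$\Sigma\Veff$. If $z\colon X\to R$ factors through it, the two lemmas give
$z\equiv\varphi_0^n(z)=0$ modulo $\ia R^\bi(X)$. Applying this to all the
bigraded suspensions of $X$, we obtain
\[R^\bi(X)=H^\bi(X)+\ia R^\bi(X).\]

An element of $R^{p,q}(X)$ can thus be written $x+\sum_\alpha g_\alpha
z_\alpha$, where $x\in H^{p,q}(X)$, each $g_\alpha$ is some $\xi_i$ or
$\tau_i$, and $z_\alpha\in R^{p_\alpha,q_\alpha}(X)$. In view of the
bidegrees of $\xi_i$ and $\tau_i$, we have $p_\alpha-q_\alpha>p-q$. By (V1),
$R^{p,q}(X)=0$ for $p-q$ large. The proposition follows from
Lemma~\ref{lemma-monomials} by descending induction on $p-q$.

\subsection{The monomials $\omega_J$ are independent}
\label{subsection-independence}

\begin{definition}
For $J=(\varepsilon_0,r_1,\varepsilon_1,\dots)$, we put
$s_i=\sum_{j\geq i}(r_j+\varepsilon_j)\ell^{j-i}$ and
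\[P^J=\beta^{\varepsilon_0}P^{s_1}\beta^{\varepsilon_1}P^{s_2}\cdots
\in H^{p_J,q_J}(H).\]
We order the sequences $J$ first by the weight $q_J$, and then
lexicographically from the right.
\end{definition}

Since $s_i-\ell s_{i+1}-\varepsilon_i=r_i$, the $P^J$ are exactly the
admissible monomials. There are finitely many in each weight.

A morphism $\theta\colon H\to\Sigma^{p,q}H$ extends uniquely along $\lambda$
to a morphism of $H$-modules $\acc{\theta}{-}\colon R\to\Sigma^{p,q}H$. Thus
$\acc{\theta}{\lambda(x)}=\theta(x)$.

Suppose that $\omega_J$ has $n$ factors, counted with multiplicity, and let
$m$ be large. We define two external products $y_J$ and $y'_J$ in
$H^\bi((S_m)^n)$. To obtain $y_J$, replace each factor $\tau_i$ of $\omega_J$
by $u$ and each factor $\xi_i$ by $v$. To obtain $y'_J$, replace each factor
$\tau_i$ or $\xi_i$ by $v^{\ell^i}$. By Proposition~\ref{proposition-lambda},
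the coefficient of $y'_J$ in $\lambda(y_J)$ is $\pm\omega_J$. Hence
\begin{equation}\label{equation-pairing}
\acc{\theta}{\omega_J}=\pm\bigl(\text{coefficient of $y'_J$ in
$\theta(y_J)$}\bigr).
\end{equation}

The following lemma is Milnor's \cite[Lemma~8]{milnor}; its motivic version
is in \cite[\S12]{voevodsky-reduced}.

\begin{lemma}\label{lemma-triangular}
We have $\acc{P^I}{\omega_J}=0$ if $I<J$, and $\acc{P^J}{\omega_J}=\pm1$.
\end{lemma}

The element $\acc{P^I}{\omega_J}\in H^\bi$ has weight $q_I-q_J$, so it is
zero if $q_I<q_J$. If $q_I=q_J$, we may compute \eqref{equation-pairing}
modulo $\im$. The multiples of $\im$ are stable under $\beta$, which is a
derivation, and under the $P^s$, by Proposition~\ref{proposition-cartan}.

Say that a factor $v^{\ell^a}$ has height $a$. Modulo $\im$, the operations
act as follows on an external product of classes $u$ and $v^{\ell^a}$. The
Bockstein gives the signed sum of all ways of changing one $u$ into $v$. The
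operation $P^s$ gives the sum of all ways of choosing factors $v^{\ell^a}$
whose exponents add up to $s$, and raising their heights by one. We must count
the ways of going from $y_J$ to $y'_J$ by applying the letters of $P^I$ from
right to left. A factor which corresponds to $\tau_j$ or $\xi_j$ will be said
to have index $j$; it must end at height $j$.

Suppose that $I$ and $J$ agree to the right of $\varepsilon_i$. We claim that
all the moves made before $\beta^{\varepsilon_i}$ are forced: they bring each
factor of index $j>i$ to height $j-i$ and leave the others untouched. This is
trivial for large $i$, and we argue by descending induction. Only the $i$
letters $P^{s_i},\dots,P^{s_1}$ remain to raise the heights. So if $\tau_i$
occurs in $\omega_J$, the corresponding $u$ must be changed now. This
requires $\varepsilon_i(I)\geq\varepsilon_i(J)$, and equality leaves no
choice. Assume that equality holds and that $i\geq1$. The next letter must
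raise all the factors of index $j\geq i$, whose exponents add up to $s_i(J)$.
This requires $s_i(I)\geq s_i(J)$, that is, $r_i(I)\geq r_i(J)$. In case of
equality no other factor moves, which proves the claim for $i-1$.

Consequently there is no way if $I<J$, and exactly one if $I=J$.

\begin{theorem}\label{theorem-dual}
The classes $\omega_J$ define an isomorphism of $H$-modules
\[\bigoplus_J\Sigma^{p_J,q_J}H\xrightarrow{\ \sim\ }H\wedge H.\]
\end{theorem}

It is enough to show that this morphism is bijective on maps from a compact
spectrum $X$. Surjectivity is Proposition~\ref{proposition-generation}.
Suppose that a finite sum $\sum_J\omega_Jx_J$ is zero, and that $I$ is the
smallest index with $x_I\neq0$. Applying $\acc{P^I}{-}$ and
Lemma~\ref{lemma-triangular} gives $x_I=0$, a contradiction.

\section{Endomorphisms of $H$ and stable operations}
\label{section-endomorphisms}

Let $A^\bi$ be the free left $H^\bi$-module on the admissible monomials. A
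morphism $H\to\Sigma^{p,q}H$ is called stably phantom if the stable operation
it induces is zero.

\begin{theorem1}\label{theorem-main}
Let $k$ be a perfect field, $\ell$ a prime invertible in $k$, and
$(p,q)\in\mathbf Z^2$.
\begin{itemize}
\item A morphism $H\to\Sigma^{p,q}H$ which acts by zero on the cohomology of
the smooth varieties $(S_m)^n$ is zero. In particular, every stably phantom
morphism is zero.
\item The canonical maps
\[A^{p,q}\longrightarrow\Hom_{\SH(k)}(H,\Sigma^{p,q}H)\longrightarrow
\{\text{stable operations of bidegree }(p,q)\}\]
are isomorphisms.
\end{itemize}
\end{theorem1}

By Theorem~\ref{theorem-dual}, the map
$\theta\mapsto(\acc{\theta}{\omega_J})_J$ is an isomorphism
\[\Hom_{\SH(k)}(H,\Sigma^{p,q}H)=\Hom_{H}(H\wedge H,\Sigma^{p,q}H)
\xrightarrow{\ \sim\ }\prod_JH^{p-p_J,q-q_J}.\]
The first assertion now follows from \eqref{equation-pairing}. Together with
Lemma~\ref{lemma-lift}, it shows that endomorphisms of $H$ correspond
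bijectively to stable operations. In particular, the endomorphisms chosen to
represent the $P^i$ were unique.

In the product above, only the finitely many $J$ with $q_J\leq q$ contribute.
The same is true in $A^{p,q}=\bigoplus_IH^{p-p_I,q-q_I}\cdot P^I$. The map
from $A^{p,q}$ to the product is given by the finite matrix
$(\acc{P^I}{\omega_J})$. By Lemma~\ref{lemma-triangular}, this matrix is
triangular with diagonal entries $\pm1$. The map is therefore bijective, and
the theorem is proved.

\appendix
\section{Effectivity and norms for the spectrum $H$}

\begin{proposition1}\label{proposition-effective}
For $n\geq1$, the suspension spectrum of $K_n$ belongs to $T^n\wedge\Veff$.
Hence $H\in\Veff$.
\end{proposition1}

The effectivity of $H$ is usually obtained together with the zero slice of
the sphere \cite{voevodsky-slice,levine}, but it is more elementary. The
argument below adapts the retraction of \cite[\S3]{voevodsky-reduced}.

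Let $\PP^{n-1}$ be the hyperplane at infinity of $\Aff^n\subset\PP^n$, and
consider the quotient presheaves
\[K'=\Ftr(\PP^n)/\Ftr(\PP^{n-1}),\qquad K''=\Ftr(\PP^n)/\Ftr(\PP^n-\{0\}).\]
The map $K_n\to K''$ is an isomorphism on Nisnevich stalks. Indeed, an
integral scheme which is finite over a henselian local scheme is local, so
any map from it to $\PP^n$ lands in $\Aff^n$ or in $\PP^n-\{0\}$. The map
$K'\to K''$ is an $\Aff^1$-equivalence: its kernel has an acyclic Suslin
complex, because $\PP^n-\{0\}$ is a line bundle over $\PP^{n-1}$.
Translations preserve $\PP^{n-1}$, so we can define
\[h\colon K'\times\Aff^n\to K'',\qquad(Z,a)\mapsto Z-a,\]
where $Z-a$ is the translate of the cycle $Z$. This is an $\Aff^1$-equivalence,
since its restriction to $K'\times\{0\}$ is one.

For $Y\in Sm/k$ and $Z\in K'(Y)$, call a closed subset $W\subset
Y\times\Aff^n$ a \emph{support} of $Z$ if $W$ is quasi-finite over $Y$ and
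the map $h(Z,-)\colon Y\times\Aff^n\to K''$ is zero outside $W$. Supports
exist: take the part at finite distance of the support of a cycle
representing $Z$. They are stable under finite unions and under inverse
images. Let $\mathcal C$ be the category of triples $(Y,Z,W)$, in which a
morphism $(Y',Z',W')\to(Y,Z,W)$ is a map $f\colon Y'\to Y$ such that
$f^\star Z=Z'$ and $f^{-1}W\subset W'$. Forgetting $W$ makes $\mathcal C$ a
fibred category over the category of pairs $(Y,Z)$. Its fibres are cofiltered
ordered sets, hence contractible, so the forgetful functor is cofinal
\cite[Lemma~4.1.3.2]{lurie}. Thus $\colim_{\mathcal C}Y=K'$, and $h$ induces
a factorization
\[(K'\times\Aff^n)_+\longrightarrow
\colim_{\mathcal C}\frac{Y\times\Aff^n}{(Y\times\Aff^n)-W}
\longrightarrow K''.\]
The composite is equivalent to $K''_+\to K''$, which has a section in
$\SH(k)$. So $K_n$ is stably a retract of the middle term.

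Each $W$ has codimension at least $n$. As $k$ is perfect, $W$ has a finite
stratification by smooth schemes $W_i$ with trivial normal bundles, of ranks
$c_i\geq n$. By homotopy purity \cite{morel-voevodsky}, the corresponding
quotient is an iterated extension of the $T^{c_i}\wedge W_{i+}$. It therefore
belongs to $T^n\wedge\Veff$, and so does the colimit.

\begin{proposition1}\label{proposition-mu}
With the notation of \S\ref{subsection-norms}, there is a unique morphism
$\mu\colon N(H)\to H_S$ which preserves the unit. It is multiplicative, it
commutes with base change, and it is the multiplication when $\pi$ is split.
\end{proposition1}

A coherent version is constructed with cycles in \cite[\S14]{bachmann-hoyois},
for integral coefficients. For our purposes, descent is enough. Let $S'\to S$
be a finite étale covering which splits $\pi$, with \v Cech nerve
$S'_\bullet$. For $F\in\SH(S)$, consider the morphism
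\[\map(F,H_S)\longrightarrow\Tot\map(F_{S'_\bullet},H_{S'_\bullet}),\]
where $\map$ denotes the mapping spectrum. If $F=Y_+$ with $Y\in Sm/S$, each
of these mapping spectra is a discrete group of locally constant
$\Fl$-valued functions, and such functions form an étale sheaf. So the
mapping spectra have no homotopy in degrees $>0$, and the fibre of the
morphism has none in degrees $\geq-1$. Both properties are stable under
colimits and extensions in $F$. For very effective $F$, the group $[F,H_S]$
is therefore the equalizer of
\[[F_{S'},H_{S'}]\rightrightarrows[F_{S'\times_SS'},H_{S'\times_SS'}].\]

By (N1), this applies to $F=N(H^{\wedge n})$. Over $S'$ and over
$S'\times_SS'$, this spectrum is $H^{\wedge n\ell}$, which has exactly one
unit-preserving morphism to $H$ by Corollary~\ref{corollary-weight-zero}. So
there is exactly one over $S$. The case $n=1$ gives $\mu$, and the case $n=2$
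shows that $\mu$ is multiplicative. The other assertions follow from
uniqueness.

\end{document}
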